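\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm,a4wide}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[thm]{Remark}
\newcommand{\CC}{\mathbb{C}}
\newcommand{\ZZ}{\mathbb{Z}}
\newcommand{\g}{\mathfrak{g}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\sll}{\mathfrak{sl}}
\newcommand{\Lc}{\mathcal{L}}
\newcommand{\Fc}{\mathcal{F}}
\newcommand{\Dc}{\mathcal{D}}
\newcommand{\Hc}{\mathcal{H}}
\newcommand{\Wc}{\mathcal{W}}
\newcommand{\Rc}{\mathcal{R}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\ot}{\otimes}
\newcommand{\al}{\alpha}
\newcommand{\ga}{\gamma}
\newcommand{\de}{\delta}
\newcommand{\ka}{\kappa}
\newcommand{\la}{\lambda}
\newcommand{\om}{\omega}
\newcommand{\si}{\sigma}
\newcommand{\tr}{\operatorname{tr}}
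\newcommand{\id}{\operatorname{id}}
\newcommand{\qdet}{\operatorname{qdet}}

\begin{document}

\title{\Large\bf The center of the completed quantum affine algebra}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We find the whole center of the completed quantum affine algebra $U_q(\wh\g)$ for any simple Lie algebra $\g$, any complex $q$ which is not a root of unity and any level. At the critical level it is the completed polynomial algebra in the Sugawara operators of the fundamental representations. The Harish-Chandra homomorphism is a Poisson isomorphism from the center onto the $q$-deformed classical $\Wc$-algebra, as conjectured by Frenkel and Reshetikhin. We also find the endomorphisms of all Verma modules at the critical level. In type $A$ it follows that the operators of Frappat, Jing, Molev and Ragoucy and the quantum determinants generate the center.
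\end{abstract}

\section{Introduction}

The Feigin--Frenkel theorem \cite{FF}, \cite{F} describes the center of the completed enveloping algebra of an affine Lie algebra $\wh\g$ at the critical level. It is a completed polynomial algebra, Poisson isomorphic to a classical $\Wc$-algebra. Central elements for $U_q(\wh\g)$ were constructed by Reshetikhin and Semenov-Tian-Shansky \cite{RS}, who attached a series $\ell_V(z)$ to each finite-dimensional module $V$. Ding and Etingof \cite{DE} proved that these series are multiplicative in $V$ and that, for formal $q$, they produce all singular vectors of a generic Verma module. Frenkel and Reshetikhin expected the $\ell_V(z)$ to generate the center \cite[Sec.~1.2]{FR96}, and conjectured that the center is Poisson isomorphic to the $q$-deformed classical $\Wc$-algebra; see \cite{FR96} and \cite[Conjecture~3]{FR99}. They identified the Poisson algebra generated by these series for $\sll_2$, and outlined the case of $\sll_n$, by means of a free field realization.

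In type $A$, Frappat, Jing, Molev and Ragoucy \cite[Theorem~3.2]{FJMR} gave explicit central series for the fundamental representations and found their Harish-Chandra images. Their construction was extended to all Young diagrams in \cite{JLM} and to $\gl_{M|N}$ in \cite{JLZ}. These works leave open whether there are other central elements. The upper bounds known to us, in \cite{DE} for Verma modules and in \cite{KM} for a quantum vertex algebra of type $A$, require a formal parameter and do not describe the center of the completed algebra.

In this paper we determine that center in all untwisted types, for all $q$ other than roots of unity and at all levels (Theorem~\ref{thm:main}). We then prove the Frenkel--Reshetikhin conjecture (Theorem~\ref{thm:poisson}). Here the Harish-Chandra homomorphism replaces the free field realization, and the classical $\Wc$-algebra is understood as the algebra topologically generated by the coefficients of the $q$-characters. We also show that the endomorphism algebra of every Verma module at the critical level is freely generated by Sugawara operators (Theorem~\ref{thm:verma}). This removes both genericity assumptions from the corresponding result of \cite{DE}; see \cite{F} for the classical counterpart. The last section gives the consequences for the operators of \cite{FJMR} and compares the completions in use.

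We first identify central elements with twisted traces on the quantum loop algebra, adapting the finite type constructions of Drinfeld \cite{Dr}, Rosso \cite{Ro} and Tanisaki \cite{Ta}. We then classify the traces by their leading terms. The appearance of symmetric Laurent polynomials at this step is modeled on the Weyl modules of Chari and Pressley \cite{CP01} and on the cell filtration of Beck and Nakajima \cite{BN}. Neither the classical limit nor the Feigin--Frenkel theorem is used.

\section{Quantum affine algebra}\label{sec:qaa}

Let $\al_i$ and $\om_i$, $i\in I$, be the simple roots and fundamental weights of a simple Lie algebra $\g$. We use the standard notation $Q$, $Q_+$, $P$, $P_+$, $W$, $\rho$, and write $\la=\sum\la_i\om_i$ for weights. Short roots have squared length $2$. The highest root is $\theta$, and $\al_0=\de-\theta$, where $\de$ is orthogonal to all weights and to itself. Let $q\in\CC^*$ be a number which is not a root of unity. Fix $\log q$ and put $q_i=q^{(\al_i,\al_i)/2}$.

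For $\ga\in\CC^*$ let $U$ be the quantum affine algebra with $K_\de=\ga$. It is generated by $E_i,F_i$ with $i\in I\cup\{0\}$ and the group $\{K_\mu\mid\mu\in P\}$, subject to the quantum Serre relations and
\[
K_\mu E_i=q^{(\mu,\al_i)}E_iK_\mu,\quad K_\mu F_i=q^{-(\mu,\al_i)}F_iK_\mu,\quad
[E_i,F_j]=\de_{ij}\frac{K_i-K_i^{-1}}{q_i-q_i^{-1}},
\]
where $K_{\mu+d\de}=\ga^dK_\mu$ and $K_i=K_{\al_i}$. We have $U=U^-\ot U^+\ot U^0$, with $U^\pm$ and $U^0$ independent of $\ga$. The algebra with $\ga=1$ is the quantum loop algebra $A$. The formulas
\[
\Delta E_i=E_i\ot1+K_i\ot E_i,\qquad \Delta F_i=F_i\ot K_i^{-1}+1\ot F_i,\qquad \Delta K_\mu=K_\mu\ot K_\mu
\]
and their flips define homomorphisms $\Delta,\Delta^{\rm op}:U\to U\ot A$. They make $A$ a Hopf algebra, with antipode $S$.

Write the weight of a homogeneous element as $|u|=\bar u+(\deg u)\de$, where $\bar u\in Q$ is its \emph{finite weight}. We call $u$ \emph{raising} if $\bar u\in Q_+\setminus\{0\}$, and \emph{lowering} if $-\bar u\in Q_+\setminus\{0\}$. Put $\si_z(u)=z^{\deg u}u$ and
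\[
\eta=(\rho,\theta)+(\theta,\theta)/2,\qquad \ka=\ga^2q^{2\eta}.
\]
Then $S^2(a)=K_{-2\rho}\,\si_{q^{-2\eta}}(a)K_{2\rho}$ in $A$. The \emph{critical level} is $\ga=q^{-\eta}$, and there $\ka=1$.

Let $J_m$ be the left ideal generated by the homogeneous elements of $U^+$ of degree at least $m$. Since $J_mF_0\subset J_{m-1}$ and right multiplication by the other generators preserves $J_m$, the completion
$\wt U=\varprojlim U/J_m$
is an algebra. We denote its center by $Z$ and the closure of $J_m$ by $\wt J_m$.

We will use the following known facts. Several of them were first proved over $\CC(q)$; they specialize to our $q$ because the structure constants have poles only at zero and at roots of unity (see \cite{BN}, \cite{Ga} for integral bases).

\medskip\noindent{\bf (A) Drinfeld generators} \cite{B1}, \cite{CP95}, \cite{Da}, \cite{FR99}.
The algebra $A$ has Drinfeld's presentation by $x^\pm_{i,r}$, $h_{i,r}$ and $K_\mu$. The $h_{i,\pm r}$ with $r>0$ generate polynomial subalgebras $H^\pm\subset U^\pm$, and $H=H^+\ot H^-$ is a commutative subalgebra of $A$. We rescale $h_{i,r}$ so that the $q$-character variable $Y_{j,a}$ corresponds to the eigenvalue $\de_{ij}a^r$, and set
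\[
\sum_{r\geqslant0}p^\pm_{i,r}u^r=\exp\Big(-\sum_{r>0}h_{i,\pm r}u^r/r\Big).
\]
Finite-dimensional simple modules of type $1$ are classified by their Drinfeld polynomials. If the $i$-th polynomial is $\prod_a(1-au)$, then the above series act on the highest vector by $\prod_a(1-a^{\pm1}u)$. Furthermore,
\begin{equation}\label{tri}
\Delta(h_{i,r})=h_{i,r}\ot1+1\ot h_{i,r}+\text{a sum of terms (lowering)}\ot\text{(raising)}.
\end{equation}

\noindent{\bf (B) Convex bases} \cite[Propositions~3 and~7]{B2}.
There are real root vectors in $U^+$ which, together with the $h_{i,r}$, $r>0$, can be ordered so that the ordered monomials form a basis. The raising root vectors come first, then the $h_{i,r}$, then the lowering ones. If $e<e'$, then $e'e-q^{(|e|,|e'|)}ee'$ is a combination of monomials in the root vectors strictly between $e$ and $e'$. Order the monomials of each weight lexicographically by their exponents. Then permuting the factors of a monomial multiplies it by $q^{(|e|,|e'|)}$ for each inverted pair, modulo smaller monomials. There is a similar basis of $U^-$.

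More generally, for each $w\in W$ the algebra $U^+$ has such a basis in which the first root vectors are those with finite weights in $wQ_+\setminus\{0\}$ and the imaginary part is $T_w(H^+)$, for a lift $T_w$ of $w$ to Lusztig's braid group action; see \cite[Sec.~3]{BN}, \cite{It}.

Let $U^\pm_\uparrow$ be the span of the raising elements of $U^\pm$. By moving a raising root vector to the right, we see that the elements of $U^\pm$ of finite weight zero lie in $H^\pm+U^\pm U^\pm_\uparrow$.

\medskip\noindent{\bf (C) Garland identities} \cite[Proposition~3.5]{CP91}.
For $i\in I$ let $E_i'\in U^+$ and $F_i'\in U^-$ be the elements of weights $\pm(\de-\al_i)$ which equal $x^-_{i,1}$ and $x^+_{i,-1}$ up to invertible factors from $U^0$. Then $[E'_i,F'_i]\in U^0$ and
\begin{equation}\label{gar}
E_i^{\,r}(E_i')^r\in\CC^*p^+_{i,r}+U^+U^+_\uparrow,\qquad
(F'_i)^rF_i^{\,r}\in\CC^*p^-_{i,r}+U^-U^-_\uparrow .
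\end{equation}
The reference gives these congruences modulo the left ideal generated by the $x^+_{i,k}$. The form \eqref{gar} follows from the last statement in (B).

\medskip\noindent{\bf (D) The $R$-matrix} \cite{Da}, \cite{Ta}, \cite{TK}.
Let $\Theta=\sum_k y_k\ot x_k$, where $x_k$ runs over the basis of $U^+$ in (B) and $y_k\in U^-$ over the dual basis for the Drinfeld pairing. Let $\Pi$ be the operator acting as $K_{-\mu}\ot1$ when the second factor has weight $\mu$, and put $\Psi={\rm Ad}\,\Pi\circ(\id\ot\si_\ga^{-1})$. Then
\begin{gather}
\Delta(u)\Theta=\Theta\,\Psi(\Delta^{\rm op}u),\qquad
\Delta^{\rm op}(u)\Theta_{21}=\Theta_{21}\Psi(\Delta u),\label{int}\\
\begin{aligned}
(\id\ot\Delta)\Theta&=\sum y_ky_l\ot x_kK_{|x_l|}\ot x_l,\\
(\Delta\ot\id)\Theta&=\sum y_l\ot y_kK_{-|x_l|}\ot x_kx_l.
\end{aligned}\label{cop}
\end{gather}
For $\Rc=\Theta\Pi$ over $A$ we have $\Delta(a)\Rc=\Rc\Delta^{\rm op}(a)$ and $\Rc^{-1}=(\id\ot S)\Rc=(S^{-1}\ot\id)\Rc$. Finally, $\Theta=\Theta^{>}\Theta^0\Theta^{<}$. Here $\Theta^>$ and $\Theta^<$ are the ordered products of $q$-exponentials of multiples of $F_\beta\ot E_\beta$, over the raising and the lowering root vectors $E_\beta$ respectively, and
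\[
\Theta^0=\exp\Big(-\sum_{r>0}\sum_{i,j\in I}\frac{c_{ij}(r)}{r}\,h_{i,-r}\ot h_{j,r}\Big),\qquad
\big(c(r)^{-1}\big)_{ij}=\frac{q^{r(\al_i,\al_j)}-q^{-r(\al_i,\al_j)}}{(q_i^r-q_i^{-r})(q_j^r-q_j^{-r})}.
\]

\section{Main theorem}

Let $\dot A=\bigoplus_\mu A1_\mu$ be the modified form of $A$, with $\mu$ running over $\frac12P$. Thus the $1_\mu$ are orthogonal idempotents, $K_\nu1_\mu=q^{(\nu,\mu)}1_\mu$ and $a1_\mu=1_{\mu+\bar a}\,a$. Consider the formal sum
\begin{equation}\label{L}
\Lc=\Theta\,\Psi(\Theta_{21})\,\Pi^2
=\sum_{k,l,\mu}y_kx_lK_{|x_l|-2\mu}\ot x_kK_{-|x_l|}y_l1_\mu
\end{equation}
with terms in $U\ot\dot A$. By \eqref{int},
\begin{equation}\label{DL}
\Delta(u)\Lc=\Lc\cdot(\id\ot\si_\ga^{-2})\Delta(u),\qquad u\in U.
\end{equation}

For a finite-dimensional $A$-module $V$ of type $1$, let $V(z)$ be its pull-back by $\si_z$. Evaluating the second factor of $\Lc$ in $V(z)$, we get $\Lc_V(z)=\Lc^+_V(z)\Lc^-_V(z)$, where $\Lc^+_V(z)$ is the image of $\Theta\Pi$ in $V(z)$ and $\Lc^-_V(z)$ is the image of $\Theta_{21}\Pi$ in $V(z/\ga)$. These are power series in $z$ and $z^{-1}$ respectively, and the coefficient of $z^{-m}$ in the second has entries in $J_m$. So the coefficients of $\Lc_V(z)$ have entries in $\wt U$. By \eqref{cop},
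\begin{equation}\label{fus}
\Lc_{V(z)\ot V'(w)}=\Lc^+_V(z)\,\Lc_{V'}(w)\,\Lc^-_V(z).
\end{equation}

Suppose that $\ka$ is a primitive $N$-th root of unity; at the critical level $N=1$. Let $V_i$ be the simple module whose $i$-th Drinfeld polynomial is $1-u^N$, the others being $1$. It has highest weight $N\om_i$ and is isomorphic to $V_i(\ka)$. So there is a unique operator $\Gamma_i$ on $V_i$ which fixes the highest vector and satisfies $a\Gamma_i=\Gamma_i\si_\ka(a)$ for $a\in A$. Put
\[
\ell_i(z)=\tr_{V_i}K_{-2\rho}\,\Lc_{V_i}(z)\,\Gamma_i=\sum_{r\in\ZZ}\ell_{i,r}z^{Nr}.
\]
Other powers of $z$ do not occur, since $\tr a\Gamma_i=\ka^{\deg a}\tr a\Gamma_i$. For $N=1$ we have $\Gamma_i=1$, and these are the series of \cite{RS} for the fundamental representations. Define the \emph{order} and the \emph{weight} of a monomial $M=\prod_k\ell_{i_k,r_k}$ as
\[
N\sum_k\max(0,-r_k)\qquad\text{and}\qquad N\sum_k\om_{i_k}.
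\]

Our main result describes the center at every level.

\begin{thm}\label{thm:main}
\begin{enumerate}
\item[\rm(i)] If $\ka$ is not a root of unity, then $Z=\CC$.
\item[\rm(ii)] If $\ka$ is a root of unity, in particular at the critical level, then the $\ell_{i,r}$ are central, and $Z$ consists of the series $\sum_Mc_MM$ with finitely many terms of each order. The coefficients $c_M\in\CC$ are unique, and the series lies in $\wt J_m$ if and only if all its terms have order at least $m$.
\end{enumerate}
\end{thm}

We begin the proof by restating the problem. A \emph{$\ka$-trace} is a linear functional $\tau$ on $\dot A$ such that
\[
\tau(ba)=\ka^{\deg a}\,\tau(ab)
\]
for all homogeneous $a,b\in\dot A$. It is \emph{locally finite} if for each $a\in A$ we have $\tau(a1_\mu)=0$ for almost all $\mu$.

Let $\Fc_m\subset A$ be the span of the words in the generators with at most $m$ letters $F_0$, and let $\Fc_{-1}=0$. Then $\Fc_k\Fc_l\subset\Fc_{k+l}$, and $\Fc_m$ is spanned by the elements $x_ky_lK_\nu$ with $\deg x_l\leqslant m$. We say that $\tau$ vanishes on $\Fc_m$ if it vanishes on all $\Fc_m1_\mu$. The space $\overline U$ of all formal linear combinations of the elements $y_kx_lK_\nu$ is a $U$-bimodule containing $\wt U$. For a functional $\tau$ on $\dot A$ set
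\[
\zeta(\tau)=(\id\ot\tau)\big((1\ot K_{-2\rho})\Lc\big)\in\overline U.
\]

\begin{lem}\label{lem:zeta}
The map $\zeta:\dot A^*\to\overline U$ is bijective, and $\zeta(\tau)$ commutes with $U$ if and only if $\tau$ is a $\ka$-trace. If $\zeta(\tau)\in\wt U$, then $\tau$ is locally finite, and $\zeta(\tau)\in\wt J_{m+1}$ if and only if $\tau$ vanishes on $\Fc_m$.
\end{lem}

\begin{proof}
By \eqref{L}, the coefficient of $y_kx_lK_{|x_l|-2\mu}$ in $\zeta(\tau)$ is $\tau(x_ky_l1_\mu)$ times a nonzero scalar. This proves everything except the criterion for commuting with $U$.

The element $\zeta(\tau)$ commutes with $U^0$ exactly when $\tau$ vanishes on elements of nonzero finite weight. Assume this, and put $\phi(a)=\tau(K_{-2\rho}a)$, $\langle\phi\rangle=(\id\ot\phi)\Lc$ and $\ga_i=\ga^{2\de_{i0}}$. Apply $\id\ot\phi$ to \eqref{DL} with $u=E_i$, and to \eqref{DL} with $u=F_i$ multiplied on the left by $1\ot K_i$. We get
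\begin{align*}
[E_i,\langle\phi\rangle]&=\big\langle a\mapsto\ga_i^{-1}\phi(aE_i)-q_i^2\phi(E_ia)\big\rangle K_i,\\
[F_i,\langle\phi\rangle]&=\big\langle a\mapsto\ga_i\phi(K_iaF_i)-q_i^{-2}\phi(F_iK_ia)\big\rangle.
\end{align*}
Since $\ga_iq_i^2=\ka^{\de_{i0}}q^{(2\rho,\al_i)}$, these commutators vanish if and only if $\tau(bE_i)=\ka^{\de_{i0}}\tau(E_ib)$ and $\tau(bF_i)=\ka^{-\de_{i0}}\tau(F_ib)$ for all $b\in\dot A$.
\end{proof}

The functional $a\mapsto\tr a\Gamma_i$ and its homogeneous components are $\ka$-traces, so the $\ell_{i,r}$ are central. Then \eqref{fus} shows, as in \cite{DE}, that a monomial $M=\prod\ell_{i_k,r_k}$ equals $\zeta(\tau_M)$, where
\begin{equation}\label{tauM}
\tau_M(a)=\text{the coefficient of }\prod_kz_k^{Nr_k}\text{ in }
\tr_{V_{i_1}(z_1)\ot V_{i_2}(z_2)\ot\cdots}\,a\,(\Gamma_{i_1}\ot\Gamma_{i_2}\ot\cdots).
\end{equation}
If $M$ has order $m$ and weight $\la$, then $\tau_M$ vanishes on $\Fc_{m-1}$, and on $A1_\mu$ for $\mu\notin\la-Q_+$. When $\ka$ is not a root of unity we put $N=\infty$ and allow only the monomial $M=1$, for which $\tau_M$ is the character of the trivial module.

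\section{Traces on the quantum loop algebra}

In this section $\tau$ is a locally finite $\ka$-trace \emph{of degree $d$}, that is, vanishing in all other degrees. Put $H_m=H\cap\Fc_m$ and
\[
\Sigma_m(\tau)=\{\mu\mid\tau(\Fc_m1_\mu)\ne0\},\qquad
\Sigma^0_m(\tau)=\{\mu\mid\tau(H_m1_\mu)\ne0\}.
\]
The second set is finite, since the degree $d$ part of $H_m$ is finite-dimensional. The trace identity gives
\begin{equation}\label{null}
\tau(\Fc_k1_\nu\Fc_{m-k})=0\qquad\text{for}\quad\nu\notin\Sigma_m(\tau).
\end{equation}

\begin{lem}\label{lem:hull}
The set $\Sigma_m(\tau)$ is a finite $W$-invariant subset of $P$. It has the same convex hull as $\Sigma^0_m(\tau)$.
\end{lem}

\begin{proof}
Let $C$ be the convex hull of $\Sigma_m^0(\tau)$. Consider the products $xy\in\Fc_m$ of weight $d\de$, where $x\in U^+$ and $y\in U^-$ are ordered monomials. Order them by the height of $-|y|$, and for a fixed $|y|$ by the orders of (B). We prove by induction that $f(\mu)=\tau(xy1_\mu)$ vanishes outside $C$.

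This is clear if $xy\in H$. Otherwise let $e$ be a real root vector occurring in $xy$, and let $b$ be the product of the other factors. Both $eb$ and $be$ are nonzero multiples of $xy$, modulo $U^0$-combinations of earlier products lying in $\Fc_m$. The identity $\tau(be1_\mu)=\ka^{\deg e}\tau(eb1_{\mu+\bar e})$ therefore gives a constant $c\ne0$ such that
\[
f(\mu+\bar e)=cf(\mu)\qquad\text{whenever}\quad\mu,\ \mu+\bar e\notin C.
\]
If $\mu\notin C$, one of the two rays from $\mu$ in the directions $\pm\bar e$ misses $C$. Since $f$ has finite support, $f(\mu)=0$. Hence $\Sigma_m(\tau)\subset C$, and this set is finite.

The quotient of $\bigoplus_\mu\Fc_m1_\mu$ by $\{a\mid\tau(\Fc_0a)=0\}$ is a left module over $U_q(\g)\subset\Fc_0$. By \eqref{null}, its set of weights is $\Sigma_m(\tau)$. As this set is finite, the module is integrable. So its weights lie in $P$ and are permuted by $W$.
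\end{proof}

\begin{lem}\label{lem:div}
If $\la$ is a vertex of the convex hull of $\Sigma_m(\tau)$, then $\ka^{\la_i}=1$ for all $i\in I$.
\end{lem}

\begin{proof}
Drinfeld's presentation shows that $x^\pm_{j,r}\mapsto x^\pm_{j,r\pm\de_{ij}}$ defines an automorphism $\vartheta$ of $A$ fixing $H$ and $U^0$. Let $\om(\mu)$ be the coefficient of $\al_i$ in $\mu$, so that $\deg\vartheta(a)=\deg a+\om(\bar a)$. Fix $\log\ka$. Then
$a1_\mu\mapsto\ka^{\om(\mu)}\tau(\vartheta(a)1_\mu)$
is again a locally finite $\ka$-trace of degree $d$. Subtracting $\ka^{\om(\la)}\tau$ from it, we get such a trace $\tau'$ with
\[
\tau'(h1_\mu)=\big(\ka^{\om(\mu)}-\ka^{\om(\la)}\big)\tau(h1_\mu),\qquad h\in H.
\]
Thus $\Sigma^0_m(\tau')\subset\Sigma^0_m(\tau)\setminus\{\la\}$, and the convex hull of $\Sigma^0_m(\tau')$ does not contain the vertex $\la$. By Lemma~\ref{lem:hull} this hull is $W$-invariant, so it does not contain $s_i\la$ either. On the other hand, $s_i\la$ is a vertex for $\tau$ and so belongs to $\Sigma^0_m(\tau)$. Hence $\ka^{\om(s_i\la)}=\ka^{\om(\la)}$, that is, $\ka^{\la_i}=1$.
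\end{proof}

Fix a real linear form $\xi$ which is positive on the simple roots and injective on $P$. The \emph{top} of a finite nonempty $W$-invariant set $\Sigma\subset P$ is the element $\la$ at which $\xi$ is largest. It is a dominant vertex of the convex hull, and
\begin{equation}\label{top}
\la+\al\notin\Sigma\quad\text{for }\al\in Q_+\setminus\{0\},\qquad
\la-k\al_i\notin\Sigma\quad\text{for }k>\la_i.
\end{equation}
The second property follows from the first by applying $s_i$.

Let $p$ be a monomial in the $p^\pm_{i,r}$, $r>0$. Its \emph{order} is the sum of the indices $r$ of its factors $p^-_{i,r}$. Let $r_i^\pm$ be the largest $r$ such that $p^\pm_{i,r}$ divides $p$, where $p^\pm_{i,0}=1$. We call $p$ \emph{$\la$-standard} if all its indices $r$ are divisible by $N$ and $r_i^++r_i^-\leqslant\la_i$ for all $i$. For $N=\infty$ only $p=1$ is standard.

\begin{prop}\label{prop:lead}
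Let $\tau\ne0$, let $m$ be minimal with $\Sigma_m(\tau)\neq\varnothing$, and let $\la$ be the top of $\Sigma_m(\tau)$. Then $\tau(p1_\la)\ne0$ for some $\la$-standard monomial $p$ of order $m$.
\end{prop}

\begin{proof}
By Lemma~\ref{lem:hull} we have $\la\in\Sigma^0_m(\tau)$. So $\tau(p1_\la)\ne0$ for some monomial $p$, whose order is $m$ by minimality. If $p^\pm_{i,r}$ divides $p$, then the trace identity and the commutativity of $H$ give $\ka^r=1$.

Suppose that $p=p'p^+_{i,r}p^-_{i,s}$ with $r,s\geqslant0$ and $r+s>\la_i$. Substitute \eqref{gar}, first for $p^-_{i,s}$ and then for $p^+_{i,r}$. The terms containing $U^\pm_\uparrow$ do not contribute, by \eqref{null} and \eqref{top}. Hence $\tau(p1_\la)$ is a multiple of
\[
\tau\big(p'E_i^{\,r}(E'_i)^r(F'_i)^sF_i^{\,s}1_\la\big).
\]
Since $[E'_i,F'_i]\in U^0$, the commutator of $(E'_i)^r$ and $(F_i')^s$ lies in $\Fc_{s-1}$. As $\tau$ vanishes on $\Fc_{m-1}$, the last expression equals
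\[
\tau\big(p'E_i^{\,r}(F'_i)^s\,1_{\la-(r+s)\al_i}\,(E'_i)^rF_i^{\,s}\big).
\]
This is zero by \eqref{null} and \eqref{top}, a contradiction. So $p$ is $\la$-standard.
\end{proof}

\begin{lem}\label{lem:matrix}
Let $N<\infty$ and $\la\in NP_+$. Let $p$ run over the $\la$-standard monomials of order $m$ and degree $d$. Let $M$ run over the monomials of weight $\la$ and order $m$ for which $\tau_M$ has degree $d$. Then the finite matrix $\big(\tau_M(p1_\la)\big)$ is square and invertible.
\end{lem}

\begin{proof}
The $\la$-weight space of the tensor product in \eqref{tauM} is one-dimensional. By \eqref{tri}, the element $p^\pm_{i,Nr}$ acts on it as $(-1)^re_r(t_1^{\pm1},\dots,t_k^{\pm1})$. Here $e_r$ is the elementary symmetric polynomial, $k=\la_i/N$, and the $t_j$ are the $N$-th powers of the spectral parameters of the factors $V_i$.

The lexicographically leading monomials of $e_r(t)$ and $e_s(t^{-1})$ are $t_1\cdots t_r$ and $t_{k-s+1}^{-1}\cdots t_k^{-1}$. They involve different variables when $r+s\leqslant k$. So taking the exponents of the leading monomial gives a bijection from the $\la$-standard monomials to the collections, indexed by $i$, of weakly decreasing integer sequences of length $\la_i/N$. These collections label the monomials $M$ of weight $\la$, and the bijection preserves order and degree. The matrix is therefore triangular, with diagonal entries $\pm1$.
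\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
A monomial of order $m$ lies in $\wt J_m$ by Lemma~\ref{lem:zeta}, so all the series in (ii) converge to central elements. Take a nonzero series, and let $m$ be the least order of its terms. Among the weights of its terms of order $m$, let $\la$ maximize $\xi$. Only the terms of order $m$ and weight $\la$ contribute to the value of $\sum c_M\tau_M$ on $H_m1_\la$, and this value is nonzero by Lemma~\ref{lem:matrix}. So the series is not in $\wt J_{m+1}$. This proves the last sentence of (ii).

Now take a nonzero homogeneous element $\zeta(\tau)\in Z$, and let $m$ and $\la$ be as in Proposition~\ref{prop:lead}. By Lemma~\ref{lem:div} we have $\la\in NP_+$ if $N<\infty$, and $\la=0$ if $N=\infty$; in the second case $m=d=0$ by the proposition. By Lemma~\ref{lem:matrix}, or trivially for $N=\infty$, we can subtract a combination of the $\tau_M$ of order $m$, weight $\la$ and degree $d$ so that the difference $\tau'$ vanishes on $p1_\la$ for all $\la$-standard $p$ of order $m$.

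The trace $\tau'$ vanishes on $\Fc_{m-1}$, and $\xi\leqslant\xi(\la)$ on $\Sigma_m(\tau')$. Proposition~\ref{prop:lead} shows that $\la\notin\Sigma_m(\tau')$. Only finitely many dominant weights satisfy $\xi\leqslant\xi(\la)$, so after finitely many such steps we get a trace vanishing on $\Fc_m$. Continuing with $m+1,m+2,\dots$ gives the required series.

Finally, the homogeneous components of any element of $Z$ are central, and for each $m$ almost all of them lie in $\wt J_m$. So their series can be added.
\end{proof}

\section{Harish-Chandra isomorphism}

From now on $Z$ is the center at the critical level, and we write $\ell_V(z)=\tr_VK_{-2\rho}\Lc_V(z)$ for any $V$. The center has the standard Poisson bracket: lift two elements to the completed algebra with variable $\ga$, divide their commutator by $\ka-1$, and put $\ga=q^{-\eta}$.

Regard $\Hc=H^-\ot H^+\ot U^0$ as a commutative algebra, and let $\wt\Hc$ be its completion with respect to the degree in $H^+$. The \emph{Harish-Chandra map} $\chi:\wt U\to\wt\Hc$ is the continuous projection which kills the elements $y_kx_lK_\nu$ containing real root vectors. By (D) and \eqref{L},
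\begin{equation}\label{chiL}
(\chi\ot\id)\Lc=\exp\Big(\sum_{j\in I}\sum_{r\ne0}b_{j,r}\ot h_{j,r}\Big)\Pi^2,
\end{equation}
where the elements
\[
b_{j,r}=-\frac1r\sum_ic_{ij}(r)h_{i,-r},\qquad b_{j,-r}=-\frac{\ga^r}{r}\sum_ic_{ij}(r)h_{i,r},\qquad r>0,
\]
freely generate $H^-\ot H^+$. So knowing $\chi(\zeta(\tau))$ is equivalent to knowing $\tau$ on all $H1_\mu$. Set
\[
Y_j(z)=q^{-(2\rho,\om_j)}K_{-2\om_j}\exp\Big(\sum_{r\ne0}b_{j,r}z^r\Big).
\]
Equip $\wt\Hc$ with the Poisson bracket of Frenkel and Reshetikhin. It is given by $\{b_{i,-r},b_{j,s}\}=\de_{rs}c_{ij}(r)$, with $U^0$ Poisson central, so that
\begin{equation}\label{FRbr}
\{Y_i(z),Y_j(w)\}=\sum_{r\ne0}c_{ij}(r)\,(w/z)^r\,Y_i(z)Y_j(w).
\end{equation}

Let $\chi_V(z)$ be the $q$-character of $V$ with $Y_{j,a}$ replaced by $Y_j(az)$. The \emph{$q$-deformed classical $\Wc$-algebra} $\Wc_q(\g)$ is the closed subalgebra of $\wt\Hc$ generated by the coefficients of all $\chi_V(z)$. By \cite{FM}, the $q$-characters span the common kernel of the screening operators.

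\begin{thm}\label{thm:poisson}
The map $\chi$ restricts to an isomorphism of topological Poisson algebras $Z\to\Wc_q(\g)$, and $\chi(\ell_V(z))=\chi_V(z)$.
\end{thm}

\begin{proof}
The formula for $\chi(\ell_V(z))$ follows from \eqref{chiL}. The $q$-characters are multiplicative, so $\chi$ is multiplicative on the monomials $M$, and hence on $Z$ by Theorem~\ref{thm:main}. By Proposition~\ref{prop:lead}, an element of $Z$ lies in $\wt J_m$ if and only if all terms of its image have $H^+$-degree at least $m$. So $\chi$ is a homeomorphism of $Z$ onto a closed subalgebra, which is $\Wc_q(\g)$.

Both brackets are biderivations, continuous in each argument. It remains to compare them on series $\ell_V(z)$ and $\ell_{V'}(w)$. We lift these by their defining formulas to arbitrary $\ga$. Label $V(z)$ and $V'(w)$ by $1$ and $2$, put $x=w/z$ and $K=K_{-2\rho}$, and let $R(x)$ be the image of $\Rc$ in $V(z)\ot V'(w)$. It is a power series in $x$. By \eqref{cop} we have $(\Delta\ot\id)\Lc_1^-=\Lc_1^-R(\ga^2x)$, where the new tensor factor acts in $V'(w)$. So \eqref{DL}, applied to the entries of $\Lc^-_1$, reads
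\begin{equation}\label{exch}
\Lc_1^-R(\ga^2x)\Lc_2=\Lc_2\Lc_1^-R(x).
\end{equation}
Modulo each $J_m$, the coefficients in this and the following identities are finite sums.

The formula for $S^2$ gives $\sum\tr Ka_{(1)}X\si_{q^{2\eta}}(Sa_{(2)})=\varepsilon(a)\tr KX$ for $a\in A$ and any operator $X$ on $V'$, where $\varepsilon$ is the counit. Since $(\id\ot\Delta)\Rc=\Rc_{12}\Rc_{13}$ and $(\id\ot S)\Rc=\Rc^{-1}$, it follows that
\[
\tr_2K_2R(y)X_2R(q^{2\eta}y)^{-1}=\tr_2K_2X_2 .
\]
Multiply \eqref{exch} by $K_1K_2\Lc_1^+$ on the left and by $R(\ka x)^{-1}$ on the right, and take both traces. Using \eqref{fus}, we obtain
\[
\ell_V(z)\ell_{V'}(w)=\tr_{1,2}K_1K_2\,\Lc_{V(z)\ot V'(w)}\,R(x)R(\ka x)^{-1}.
\]
The modules $V(z)\ot V'(w)$ and $V'(w)\ot V(z)$ have the same character as a functional on $\dot A$, since $Z$ is commutative and $\zeta$ is injective. Therefore
\[
\{\ell_V(z),\ell_{V'}(w)\}=\zeta(\psi')-\zeta(\psi),\qquad
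\psi(a)=\tr\Delta(a)\,(\partial R)R^{-1},\qquad\partial=x\frac{d}{dx},
\]
where $\psi'$ is obtained from $\psi$ by interchanging $V(z)$ and $V'(w)$.

By \eqref{chiL} we need $\psi(h)$ only for $h\in H1_\mu$. Write $R=R^>R^0R^<$, where the factors are the images of $\Theta^>$, $\Theta^0\Pi$ and $\Pi^{-1}\Theta^<\Pi$. Then
\[
(\partial R)R^{-1}=(\partial R^>)(R^>)^{-1}+R^>(\partial R^0)(R^0)^{-1}(R^>)^{-1}+R\,(R^<)^{-1}(\partial R^<)R^{-1}.
\]
With respect to the weight in the first tensor factor, $R^>$ is unipotent lower triangular, $R^<$ is unipotent upper triangular, and $\Delta(h)$ is lower triangular by \eqref{tri}. So the first summand contributes zero to $\psi(h)$. The third also contributes zero, because $R^{-1}\Delta(h)R=\Delta^{\rm op}(h)$ is upper triangular. In the second summand only the diagonal blocks matter, and there the $h_{i,r}$ act primitively.

Let $\mathsf m$ and $\mathsf m'$ run over the monomials in the $q$-characters of $V$ and $V'$, with multiplicities, and let $h_{i,r}(\mathsf m)$ denote the corresponding eigenvalue. The formula for $\Theta^0$ now gives
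\[
-\chi(\zeta(\psi))=\sum_{\mathsf m,\mathsf m'}\mathsf m(z)\,\mathsf m'(w)\sum_{r>0}\sum_{i,j}c_{ij}(r)\,h_{i,-r}(\mathsf m)\,h_{j,r}(\mathsf m')\,x^r .
\]
Since $c_{ij}(-r)=-c_{ji}(r)$, the term $\chi(\zeta(\psi'))$ is the same sum over $r<0$. By \eqref{FRbr}, the total is $\{\chi_V(z),\chi_{V'}(w)\}$.
\end{proof}

\section{Singular vectors in Verma modules}

Let $\Lambda$ be any character of $U^0$. The Verma module $M(\Lambda)$ at the critical level is generated by a vector $v$ with the relations $E_iv=0$ and $K_\mu v=\Lambda(K_\mu)v$. The algebra $\wt U$ acts on it.

\begin{thm}\label{thm:verma}
The algebra $\operatorname{End}_UM(\Lambda)$ is the polynomial algebra freely generated by the operators $\ell_{i,r}$ with $i\in I$ and $r\geqslant1$.
\end{thm}

We need the Jacobian whose classical limit was used in \cite[Lemma~3.1]{DE}. For $r\geqslant1$, substitute $Y_{j,a}\mapsto e^{\om_j}\exp(\epsilon_ja^r)$ in the $q$-character of $V_k$, and let $G_{kj}(r)\in\CC[P]$ be the derivative in $\epsilon_j$ at $\epsilon=0$.

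\begin{lem}\label{lem:jac}
We have $\det G(r)=e^\rho\prod_{\al>0}\big(1-q^{r(\al,\al)}e^{-\al}\big)$, where the product is over the positive roots of $\g$.
\end{lem}

\begin{proof}
Fix $i\in I$. By \cite{FM}, every $q$-character is a polynomial in the $Y_{j,a}^{\pm1}$ with $j\ne i$ and in the binomials $X_a=Y_{i,a}+Y_{i,aq_i^2}^{-1}\mathsf m_a$. Here $\mathsf m_a$ is a product of variables $Y_{j,ac}$ with $j\ne i$, the pairs $(j,c)$ do not depend on $a$, and the second summand has weight $\om_i-\al_i$. At $\epsilon=0$ all these generators are $s_i$-invariant.

Let $\mathbf g$ be the column whose $k$-th entry is the sum over $a$ of $a^r$ times the derivative of the $q$-character of $V_k$ in $X_a$, taken at $\epsilon=0$. It is $s_i$-invariant. By the chain rule, the $i$-th column of $G(r)$ is $e^{\om_i}(1-q_i^{2r}e^{-\al_i})\mathbf g$, and each other column is an $s_i$-invariant column plus a multiple of $\mathbf g$. So $\det G(r)$ is $e^{\om_i}(1-q_i^{2r}e^{-\al_i})$ times an $s_i$-invariant element. The same holds for the right hand side of the formula.

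The ratio of the two sides is thus $W$-invariant. Its poles lie on the hypersurfaces $e^\al=q^{r(\al,\al)}$ with $\al>0$. By invariance under the longest element $w_0$, they also lie on those with $\al<0$. The two families have no common component, so the ratio is in $\CC[P]^W$. Both sides have highest term $e^\rho$, so the ratio is $1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:verma}]
Endomorphisms correspond to singular vectors $yv$, where $y\in U^-$ has finite weight zero. Let $|y|=-d\de$, and write $y=(\id\ot\phi)\Theta$ for a functional $\phi$ on $U^+$ supported in weight $d\de$. Put $s(\mu)=q^{(2\rho,\mu)}\Lambda(K_{2\mu})$. By \eqref{int}, the condition $E_iyv=0$ reads $\phi(xE_i)=q_i^2\Lambda(K_i)^2\phi(E_ix)$ for all $x\in U^+$. Since $\ka=1$, the vector $yv$ is singular if and only if
\begin{equation}\label{tw}
\phi(xe)=s(\bar e)\,\phi(ex)\qquad\text{for all homogeneous }x,e\in U^+.
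\end{equation}

Choose a group homomorphism $\nu:\CC^*\to\mathbb R$ with $\nu(q)=1$, and $w\in W$ such that $\nu(s(w\al))\geqslant0$ for all roots $\al>0$. Then
\begin{equation}\label{nonres}
q^{r(\al,\al)}s(w\al)\ne1\qquad\text{for all }\al>0,\ r\geqslant1.
\end{equation}
Use the basis of $U^+$ attached to $w$ in (B). If a monomial of weight $d\de$ contains real root vectors, then it has the form $ex$, where its first factor $e$ has finite weight $w\al$ with $\al>0$. Let $r$ be the exponent of $e$ in the monomial. Modulo smaller monomials, $xe$ equals
\[
q^{(|e|,\,d\de-r|e|)}ex=q^{-r(\al,\al)}ex.
\]
By \eqref{tw} and \eqref{nonres}, the value $\phi(ex)$ is determined by the values on smaller monomials. So $\phi$ is determined by its restriction to $T_w(H^+)$. Hence the dimension of the space of these singular vectors is at most the dimension of the degree $d$ part of $H^+$. The latter is the number of monomials $\prod\ell_{i_k,r_k}$ with all $r_k\geqslant1$ and $\sum r_k=d$.

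It remains to show that a polynomial $f=\zeta(\tau)$ in the $\ell_{i,r}$, $r\geqslant1$, is zero if $fv=0$. By \eqref{L}, the vector $fv$ corresponds to the functional $\phi(x)=\sum_\mu s(\mu)^{-1}\tau(x1_\mu)$. On a finite-dimensional module, $T_w$ is conjugation by an operator from the image of $U_q(\g)$ which maps weight $\mu$ to weight $w\mu$. So \eqref{tauM} gives
\[
0=\phi(T_wh)=\sum_\mu s(w\mu)^{-1}\tau(h1_\mu),\qquad h\in H^+.
\]
By \eqref{chiL}, this says that $\chi(f)$ vanishes under the specialization $b_{j,-r}\mapsto0$ for $r>0$ and $q^{-(2\rho,\mu)}K_{-2\mu}\mapsto s(w\mu)^{-1}$. This specialization sends $\chi(\ell_{i,r})$ to $\sum_jG_{ij}(r)b_{j,r}$ plus a polynomial in the $b_{j,r'}$ with $0<r'<r$, where $G(r)$ is evaluated at $e^\mu=s(w\mu)^{-1}$. These matrices are invertible by Lemma~\ref{lem:jac} and \eqref{nonres}. So the images of the $\ell_{i,r}$ are algebraically independent, and $f=0$.
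\end{proof}

\section{Sugawara operators in type $A$}

Let $\g=\sll_n$ and $\ga=q^{-n}$. Let $V=V_1$ be the vector representation, with weights $\epsilon_1,\dots,\epsilon_n$. Denote by $U^{\gl}$ the critical level algebra of \cite{FJMR}, taken with $q^{-1}$ as its parameter. It is generated by the coefficients of the matrices $L^\pm(z)=\big[\sum_{r\geqslant0}l^\pm_{ij}[\mp r]z^{\pm r}\big]$. The central series of \cite[Theorem~3.2]{FJMR} are
\[
\ell^{\gl}_k(z)=\tr A^{(k)}L^+_1(z)\cdots L_k^+(zq^{2k-2})\,L^-_k(zq^{n+2k-2})^{-1}\cdots L^-_1(zq^n)^{-1}D_1\cdots D_k,
\]
where $A^{(k)}$ is the $q$-antisymmetrizer and $D$ is the image of $K_{-2\rho}$ in $V$. Omitting the factors $L^-$ gives the series $\bar\ell_k(z)$ of \cite[Corollary~3.3]{FJMR}. We complete $U^{\gl}$ with respect to the left ideals generated by all monomials in the $l^-_{ij}[r]$ of total degree at least $m$, where $\deg l^-_{ij}[r]=r$.

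\begin{cor}\label{cor:gl}
The center of the completion of $U^{\gl}$ is topologically generated by the coefficients of $\ell^{\gl}_1(z),\dots,\ell^{\gl}_{n-1}(z)$ and $\qdet L^\pm(z)$. The only relation is that the constant terms of the two quantum determinants are mutually inverse. The algebra $\mathfrak z_q(\wh\gl_n)$ of invariants of the vacuum module is freely generated by the coefficients of the positive powers of $z$ in $\bar\ell_1(z),\dots,\bar\ell_n(z)$.
\end{cor}

\begin{proof}
Let $B=\CC[c^{\pm1},g^\pm_1,g^\pm_2,\dots]$ and $g^\pm(z)=c^{\pm1}\big(1+\sum_{r>0}g_r^\pm z^{\pm r}\big)$. The $R$-matrix of \cite{FJMR} is a constant multiple of the image of $\Theta_{21}\Pi$ in $V(u)\ot V(v)$; see \cite{IFR}. So by \eqref{int} and \eqref{cop} we have the homomorphism (cf.~\cite{RS})
\[
U^{\gl}\to U\ot B,\qquad L^+(z)\mapsto g^+(z)\Lc_V^+(z),\qquad L^-(z)\mapsto g^-(z)\Lc^-_V(zq^{-n})^{-1}.
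\]
By \cite[Lemma~3.1]{FJMR}, the kernel of $A^{(k)}$ is a submodule of $V(z)\ot\dots\ot V(zq^{2k-2})$. The quotient is the $k$-th $q$-exterior power. It is $V_k(a_kz)$ for some $a_k\in\CC^*$ if $k<n$, and it is trivial if $k=n$. Hence \eqref{fus} gives
\begin{equation}\label{images}
\qdet L^\pm(z)\mapsto\prod_{j=0}^{n-1}g^\pm(zq^{2j}),\qquad
\ell_k^{\gl}(z)\mapsto\ell_k(a_kz)\prod_{j=0}^{k-1}\frac{g^+(zq^{2j})}{g^-(zq^{n+2j})}\quad(k<n).
\end{equation}

Grade $U\ot B$ by $\ZZ/n\ZZ$, giving $c$ and the $K_{\epsilon_i}$ class $1$ and giving $E_i$, $F_i$, $g^\pm_r$ class $0$. The homomorphism is an isomorphism onto the part of class $0$. Indeed, the images of $l^+_{ii}[0]^{\pm1}$, $l^+_{i,i+1}[0]$, $l^+_{n1}[-1]$ and $\qdet L^+(z)$ produce the elements $(cK_{-\epsilon_i})^{\pm1}$, $F_i$, $F_0$ and $g^+_r$. So the subalgebra generated by $L^+(z)$ and the $l^+_{ii}[0]^{-1}$ maps onto the class $0$ part of $U^-U^0\ot\CC[c^{\pm1},g^+_r]$. By \cite[Proposition~5.1]{FJMR} and (B), the weight components on both sides are free of the same finite rank over the Laurent polynomials in the $l^+_{ii}[0]$. So this map is bijective. The same applies to $L^-(z)$, and the triangular decompositions give the isomorphism.

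The algebra $U\ot B$ is generated by its class $0$ part and the central elements $c^{\pm1}$. So the center in question is the class $0$ part of the completed tensor product of $Z$ and $B$. By Theorem~\ref{thm:main}, it is freely topologically generated by $c^{\pm n}$, the $g_r^\pm$ and the $c^{2k}\ell_{k,r}$. Since $q$ is not a root of unity, \eqref{images} is a continuous invertible change of these generators.

The vacuum module is $M(\Lambda)\ot\CC[g^+_r]$ with $\Lambda$ trivial, and its invariants are the singular vectors of finite weight zero. On the generating vector, $\ell^{\gl}_k(z)$ acts as $\bar\ell_k(z)$, and $\bar\ell_n(z)=\qdet L^+(z)$. The last claim follows from Theorem~\ref{thm:verma} and \eqref{images}.
\end{proof}

\begin{remark}\label{rem:compl}
The completion in \cite{FJMR} is defined by the smaller left ideals $J'_m$ generated by the $l^-_{ij}[r]$ with $r>m$. In that topology the coefficients of $\qdet L^-(z)^{-1}$ do not tend to zero, as the character $L^-(z)\mapsto1+z^{-1}$ shows. So the coefficients of $\ell^{\gl}_n(z)$ do not converge there, and we have completed by degree instead.

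The finer completion embeds in ours. Indeed, $J'_m$ is induced from a graded left ideal of the subalgebra generated by $L^-(z)$, so it is closed in the degree topology. Hence its central elements are also series in the generators of Corollary~\ref{cor:gl}. We do not determine for $\gl_n$ which of these series converge in the finer topology.
\end{remark}

For $\sll_n$, where the finer completion is that of \cite{FR96}, we can give the exact answer. Put $L^-(z)=\Lc_V^-(zq^{-n})^{-1}$, define $J'_m\subset U$ as in the remark, and let $\wh U=\varprojlim U/J'_m$. By the same argument $\wh U\subset\wt U$. The proof below uses the method of level zero Demazure modules; cf.~\cite{Ka}.

\begin{thm}\label{thm:fine}
The center of $\wh U$ is $\varprojlim_m\CC[\ell_{k,r}\mid1\leqslant k<n,\ r\geqslant-m]$, where the transition maps send the omitted variables to zero.
\end{thm}

\begin{proof}
Expand the relation $L^-_1(u)L^-_2(v)=R(u/v)^{-1}L^-_2(v)L^-_1(u)R(u/v)$ of \cite{FJMR} in powers of $u/v$. It shows that $J'_m$ is stable under right multiplication by the coefficients of $L^-(z)$. The entries of $\Lc^-_V(z)$ are multiples of quantum minors of $L^-$ \cite[Lemma~4.7]{FJMR}. So the $\ell_{k,r}$ lie in $\wh U$ and tend to zero there as $r\to-\infty$. Thus the inverse limit maps into the center.

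Let $\Dc_m\subset A$ be the span of the words in which the letters $F_0$ form at most $m$ blocks. Let $C_m\subset U^-$ be the span of such words in the $F_i$. Then $\Dc_m=U^+C_mU^0$ and $\Dc_k\Dc_l=\Dc_{k+l}$. Since $F_0^2=0$ on each $V_k$, an element of $\Dc_m$ acts on the tensor product in \eqref{tauM} with poles of order at most $m$ in each variable. So $\tau_M$ vanishes on $\Dc_m$ unless $M$ is \emph{$m$-bounded}, that is, all its factors have $r\geqslant-m$.

For the same reason, and since $\Rc^{-1}=(S^{-1}\ot\id)\Rc$, the generators of $J'_m$ lie in $C_m^\perp U^0$. Here $C_m^\perp\subset U^+$ is the annihilator for the Drinfeld pairing. It is an ideal, because deleting letters does not increase the number of blocks. So $J'_m\subset U^-C^\perp_mU^0$. Consequently, if $\zeta(\tau)\in\wh U$ is central, then $\tau$ is nonzero on $\Dc_m1_\mu$ for only finitely many $\mu$ and in only finitely many degrees.

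We claim that any trace with this property agrees on $\Dc_m$ with a unique finite combination of $m$-bounded $\tau_M$. The theorem follows: these combinations form an element of the inverse limit, whose trace equals $\tau$ on $\bigcup\Dc_m=A$.

Let $\Sigma=\{\mu\mid\tau(\Dc_m1_\mu)\ne0\}$ be nonempty. As in Lemma~\ref{lem:hull}, it is a $W$-invariant subset of $P$. Let $\la$ be its top. Write $\equiv$ for congruence in $\Dc_k1_\la$ modulo the spaces $\Dc_j1_\nu\Dc_{k-j}1_\la$ with $\nu\notin\Sigma$. The quotients are integrable $U_q(\g)$-modules with weights in $\Sigma$, and $\tau$ respects the congruence for $k=m$.

In the simple $U_q(\g)$-module of highest weight $\la$, let a monomial $f$ in the $F_i$ take the highest vector to the lowest one. Let a monomial $e$ in the $E_i$ take the vector of weight $s_\theta w_0\la$ to the highest one. Put $b=(\la,\theta)$ and $t=eF_0^bf$. Then $\Dc_01_\la\equiv U^+f1_\la$. By \eqref{top} and $W$-invariance, $E_0f1_\la\equiv0$ and $F_0^{b+1}f1_\la\equiv0$. So $\CC[F_0]f1_\la\equiv\CC[E_0]F_0^bf1_\la$, and
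\[
\Dc_11_\la\equiv\Dc_0\,\CC[F_0]\,f1_\la\equiv\Dc_0F_0^bf1_\la\equiv\Dc_0\,t1_\la .
\]
The last step holds because a vector of weight in $W\la$ lies in the isotypic component of highest weight $\la$. Since $t$ has finite weight zero, iteration gives $\Dc_m1_\la\equiv\Dc_0t^m1_\la$.

Next, $1_\la F_i\equiv0$ for $i\in I$, so $1_\la\Dc_01_\la\equiv H^+1_\la$ by (B). By \eqref{gar} and \eqref{top} we have $p^+_{i,r}1_\la\equiv0$ for $r>\la_i$. Hence $\tau$ is determined on $\Dc_m1_\la$ by its values on the elements $p\,t^m1_\la$, where $p$ is a monomial in the $p^+_{i,r}$ with $r\leqslant\la_i$.

For a monomial $M$ of weight $\la$, the tensor product in \eqref{tauM} has $b$ factors. So $t$ acts on its highest vector as a nonzero multiple of $(z_1\cdots z_b)^{-1}$. The elements $p\,t^m$ therefore give a basis of the Laurent polynomials with all exponents at least $-m$ which are symmetric in each group of variables. Thus a unique finite combination of $m$-bounded $\tau_M$ of weight $\la$ agrees with $\tau$ on all $p\,t^m1_\la$. Subtracting it lowers the top of $\Sigma$, and existence follows by induction. Uniqueness follows by evaluating at the $\xi$-largest weight occurring in a linear relation.
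\end{proof}

\end{document}
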